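\documentclass[12pt]{article}
\usepackage{amssymb, latexsym, amsmath}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newenvironment{proof}[1][Proof]
{\noindent {\em #1.}} {\hfill $\Box$\medskip}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\heat}{(\partial_t-\Delta)}
\newcommand{\Lip}{\operatorname{Lip}}
\newcommand{\Flux}{\operatorname{Flux}}
\newcommand{\cS}{\mathcal S}

\begin{document}
\title{The mean curvature flow of area-preserving homeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that every area-preserving homeomorphism between closed
surfaces is the initial value of a unique mean curvature flow of smooth
symplectomorphisms. The flow depends continuously on the homeomorphism
and converges exponentially to a minimal Lagrangian map. Metrics of
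nonconstant curvature are allowed, and evolve by the normalized Ricci flow.
\end{abstract}

\section{Introduction}

Let $(\Sigma_1,g_1)$ and $(\Sigma_2,g_2)$ be closed connected oriented
Riemannian surfaces of the same genus and the same area. We write $K_i$
for their Gauss curvatures, $\omega_i$ for their area forms, and $c$ for
the common average of $K_i$. The metrics evolve by
\begin{equation}\label{ricci}
\partial_t g_i=(c-K_i)g_i .
\end{equation}
They exist for all time and converge smoothly and exponentially to metrics
of curvature $c$ \cite{ha,ch}. Metrics of constant curvature do not move,
and our results are new in that case as well. Give
$M=\Sigma_1\times\Sigma_2$ the product metric and the K\"ahler form
$\omega=\omega_1-\omega_2$. By a {\em solution} we mean a smooth family of
diffeomorphisms $f_t:\Sigma_1\to\Sigma_2$ with
$f_t^*\omega_2(t)=\omega_1(t)$, whose Lagrangian graphs
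$\Sigma^t\subset M$ move by mean curvature. A solution defined for
$0<t<T$ {\em starts from} $f$ if $f_t\to f$ uniformly as $t\to0$.

For constant curvature, Wang \cite{w1,w2} proved that every smooth
symplectomorphism generates a solution which exists for all time and
converges smoothly to a minimal Lagrangian graph. Smoczyk \cite{sm}
obtained this for $c\leq0$ under an angle condition. Recently P.-H.~Lee
\cite{le} extended the theorem to the coupled flow with arbitrary metrics
and showed that the convergence is exponential.

The estimates in these papers depend on a bound for the derivative of the
initial map. A comparable bound is assumed in the related work of
T.-K.~Lee and Wang \cite{lw} on almost isoclinic Lagrangians, and the
smoothing theorems of \cite{w3,cch} concern Lipschitz graphs with
restricted slope. Here we show that no differentiability is needed.

Let $\cS$ be the closure in $C^0(\Sigma_1,\Sigma_2)$ of the smooth
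symplectomorphisms for the initial area forms. By a theorem of Oh
\cite{oh1} and Sikorav \cite{si}, $\cS$ contains every homeomorphism that
preserves orientation and area. A map from which a solution starts must
belong to $\cS$, so the class of initial maps below cannot be enlarged.

\begin{thm}\label{main}
Let $f:\Sigma_1\to\Sigma_2$ be a homeomorphism preserving orientation and
area or, more generally, any element of $\cS$.
\begin{enumerate}
\item[(a)] There is a solution $f_t$, $0<t<\infty$, that starts from $f$.
Every solution that starts from $f$ coincides with it.
\item[(b)] Put $f_0=f$. The map $(f,t)\mapsto f_t$ is continuous from
$\cS\times[0,\infty)$ to $C^0$, and from $\cS\times(0,\infty)$ to
$C^\infty$.
\item[(c)] As $t\to\infty$, $f_t$ converges smoothly and exponentially to
a symplectomorphism $f_\infty$ whose graph is minimal for the limit
metrics. If the metrics have constant curvature, then (b) holds with
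$t=\infty$ included.
\item[(d)] If $f$ is Lipschitz, then as $t\to0$ we have $f_t\to f$ in
$W^{1,p}$ for all $p<\infty$, and $\Lip(f_t)\to\Lip(f)$.
\end{enumerate}
\end{thm}

Once the flow is known to be smooth for $t>0$, the first assertion of (c)
follows from \cite{w2,le}. The rest of the theorem comes from two new
estimates. The first gives existence. It is a gradient bound that depends
only on the modulus of continuity
\[
m_f(s)=\sup\{d(f(x),f(x')):\ d(x,x')\leq s\},
\]
measured in the initial metrics.

\begin{thm}\label{gradient}
There are $\epsilon,C>0$, depending only on the metrics, with the
following property. Let $f_t$ be a solution on $[0,\tau]$, let
$m=m_{f_0}$, and let $q\geq1$ satisfy
\begin{equation}\label{hyp}
\sqrt\tau+m(\sqrt\tau)<\epsilon,\qquad m(\sqrt\tau/q)<\sqrt\tau/2 .
\end{equation}
Then $|df_\tau|\leq\exp(Cq^9)$ everywhere on $\Sigma_1$.
\end{thm}

The second gives uniqueness. It takes the place of the avoidance
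principle, which is not available in codimension two. Let $\gamma$ denote
the spectral norm on the Hamiltonian group of $(\Sigma_2,\omega_2(t))$.

\begin{thm}\label{contraction}
Let $f_t$ and $\tilde f_t$ be solutions on $[t_0,t_1]$ and put
$h_t=f_t\circ\tilde f_t^{-1}$. If $h_{t_0}$ is Hamiltonian, then so is
every $h_t$, and
\[
\gamma(h_{t_1})\leq e^{c(t_1-t_0)}\gamma(h_{t_0}).
\]
\end{thm}

Theorem \ref{main} has two consequences that can be stated at once.

\begin{cor}\label{retract}
For metrics of constant curvature, the flow is a strong deformation
retraction of the space of orientation- and area-preserving homeomorphisms
onto the space of minimal symplectomorphisms. It commutes with
orientation-preserving isometries, and at every positive time it takes
values in smooth symplectomorphisms.
\end{cor}

\begin{cor}\label{approx}
Every Lipschitz homeomorphism $f$ between closed oriented surfaces that
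preserves orientation and area is the limit, in $W^{1,p}$ for all
$p<\infty$, of smooth symplectomorphisms whose Lipschitz constants tend to
$\Lip(f)$.
\end{cor}

The homotopy type in Corollary \ref{retract} is known (see \cite{fa}).
What is new is the canonical smoothing. Without the constraint on the
Jacobian, smooth approximation of planar bi-Lipschitz maps is due to
Daneri and Pratelli \cite{dp}. We do not know an earlier proof with the
constraint.

The proof of Theorem \ref{gradient} combines three familiar devices:
two-point functions as in Andrews--Clutterbuck \cite{ac}, the quartic
penalty from level set flow \cite{es}, and Korevaar's exponential cutoff
\cite{ko}, which was used for graphical hypersurface flows in \cite{eh}.
Theorem \ref{contraction} rests on the relation between Lagrangian angles
and Floer indices, which Thomas and Yau \cite{ty} used to prove uniqueness
of special Lagrangians. Invariance of Floer cohomology under flows of this
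type was studied in \cite{pw}.

\section{Background material}

Constants $C$ depend only on the metrics unless we say otherwise, and
$|df|$ is the operator norm. We use the following theorem for smooth data.
It is Theorem 1.1 of \cite{le}. For constant curvature it is due to Wang
\cite{w1,w2}, apart from the rate.

\begin{thm}\label{smooth}
Every smooth symplectomorphism $f_0$ generates a solution on $[0,\infty)$.
This solution converges smoothly and exponentially to a symplectomorphism
whose graph is minimal for the limit metrics.
\end{thm}

Let $f$ be a symplectomorphism. At each point there are positive
orthonormal bases $a_1,a_2$ and $b_1,b_2$ with $df(a_1)=\lambda b_1$ and
$df(a_2)=\lambda^{-1}b_2$, where $\lambda=|df|\geq1$. Write
$\lambda=\cot\varphi$ with $0<\varphi\leq\pi/4$. Then
\begin{equation}\label{frame}
e_1=\sin\varphi\,a_1+\cos\varphi\,b_1,\qquad
e_2=\cos\varphi\,a_2+\sin\varphi\,b_2
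\end{equation}
is an orthonormal basis of the tangent plane of the graph. The function
$\eta=*(\omega_1+\omega_2)=\sin2\varphi=2\lambda/(1+\lambda^2)$ satisfies
\begin{equation}\label{split}
|df|\leq2/\eta,\qquad |e_1-b_1|=|e_2-a_2|\leq\eta .
\end{equation}
So where $\eta$ is small, the tangent plane is close to the product of a
line in $T\Sigma_1$ and a line in $T\Sigma_2$.

Along a solution, in the normal parametrization, we have
(\cite{w1}, \cite[Section 2]{le})
\begin{equation}\label{eta}
\begin{split}
\heat\eta&=(2|A|^2-|H|^2)\eta+\tfrac12(K_1+K_2)\eta(1-\eta^2)\\
&\geq\tfrac23|A|^2\eta-C_0\eta .
\end{split}
\end{equation}
In particular $e^{C_0t}\min\eta$ is nondecreasing. In nonparametric form
the flow is
\begin{equation}\label{nonpar}
\partial_tf=G^{ij}\nabla_i\nabla_jf,\qquad G=g_1+f^*g_2 .
\end{equation}

The next lemma is a uniform version of the blow-up argument of \cite{w1}.

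\begin{lem}\label{curv}
If $\eta\geq\delta>0$ along a solution on $[t_0,t_0+\tau]$ with
$\tau\leq1$, then $|\nabla^kdf|\leq C(k,\delta)\tau^{-k/2}$ at time
$t_0+\tau$.
\end{lem}

\begin{proof}
Since $|df|\leq2/\delta$, the norms $|A|$ and $|\nabla df|$ are
comparable. Once they are bounded, interior Schauder estimates for
(\ref{nonpar}) control all higher derivatives. It is therefore enough to
bound $(t-t_0)|A|^2$.

If there is no bound, take a sequence of counterexamples and rescale each
by $|A|$ at a maximum point of $(t-t_0)|A|^2$. The metrics have uniformly
bounded geometry, so a subsequence converges smoothly to a mean curvature
flow of entire graphs $S^t\subset\R^2\times\R^2$, $t\leq0$. These graphs
are uniformly Lipschitz and satisfy $|A|^2\leq2$, $0\in S^0$,
$|A|(0,0)=1$ and $\heat\eta\geq\frac23\delta|A|^2$.

Let $\Psi=(4\pi|t|)^{-1}e^{-|z|^2/4|t|}$. By Huisken's monotonicity
formula \cite{ec}, $\int_{S^t}\Psi$ is nonincreasing with limit $1$ at
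$t=0$, and
\[
\frac d{dt}\int_{S^t}(1-\eta)\Psi\leq-\frac{2\delta}3\int_{S^t}|A|^2\Psi .
\]
The Lipschitz bound gives $\int_{S^t}\Psi\leq C(\delta)$. Hence
$|t_j|\int_{S^{t_j}}|A|^2\Psi\to0$ for some $t_j\to-\infty$.

Write $|t_j|^{-1/2}S^{t_j}$ as the graph of $u_j$. These maps are
uniformly Lipschitz and their graphs have Gaussian area at least $1$, so
$u_j(0)$ is bounded. Also $D^2u_j\to0$ in $L^2_{loc}$. A subsequence thus
converges to an affine map, with $Du_j$ converging almost everywhere. By
dominated convergence the Gaussian areas tend to that of a plane, which is
at most $1$. So $\int_{S^t}\Psi\equiv1$ and $S^t=\sqrt{|t|}\,S^{-1}$. As
$|A|$ stays bounded up to $t=0$, the flow is flat. This contradicts
$|A|(0,0)=1$.
\end{proof}

We shall often use that $m_f(ks)\leq(k+1)m_f(s)$ for $k>0$.

\begin{lem}\label{barrier}
For a solution that is smooth up to $t=0$, and for $t\leq1$,
\begin{equation}\label{initial}
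\sup_x d(f_t(x),f_0(x))\leq C\big(\sqrt t+m_{f_0}(\sqrt t)\big).
\end{equation}
\end{lem}

\begin{proof}
Fix an embedding of $M$ in a Euclidean space. For $p\in\Sigma^t$ let
$u=|\cdot-p|^2$. Along the flow, $\heat u$ is minus the tangential trace
of the Hessian of $u$ on $M$, and so is at least $-C$. The maximum
principle gives $\min_{\Sigma^0}u\leq Ct$. Thus $(x,f_t(x))$ lies within
$C\sqrt t$ of some point $(x_0,f_0(x_0))$, and (\ref{initial}) follows.
\end{proof}

\section{A gradient estimate}

In this section we prove Theorem \ref{gradient}. We compare two points of
the graph at which $\eta$ is small. By (\ref{split}), the second
variations in the two factors of $M$ can then be chosen independently. We
move the two points together in $\Sigma_1$ and separately in $\Sigma_2$.

\medskip
\noindent{\em Step 1: the two-point function.}
Put $\mu=1+m(\sqrt\tau)/\sqrt\tau$. By (\ref{hyp}), $\mu\leq2q$ and
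$\mu\sqrt\tau\leq\epsilon$. We replace $g_i(t)$ by
$\tau^{-1}g_i(\tau t)$, so that the solution is defined on $[0,1]$. This
does not change $\eta$ or $|df|$. The curvatures and the time derivatives
of the metrics are now bounded by $C\tau$, and the injectivity radii are
at least $C^{-1}\tau^{-1/2}$.

For $p=(x,y)$ and $p'=(x',y')$ in $M$, let $\rho=d(x,x')$ and
$r=d(y,y')$ in the rescaled metrics at time $t$. Define
\[
\Phi(p,p',t)=r^2-q^4\rho^4+t-\tfrac12 .
\]
On $\Sigma^0\times\Sigma^0$ we have $\Phi<0$. Indeed, $r\leq\frac12$ if
$q\rho\leq1$, and $r\leq\frac12(q\rho+1)\leq q\rho$ if $q\rho\geq1$.

On $\Sigma^t\times\Sigma^t$, Lemma \ref{barrier} gives
$r\leq C\mu(1+\rho)$. Where $\Phi\geq0$ we therefore have
$q^4\rho^4\leq Cq^2(1+\rho)^2$. This implies $\rho\leq C$, and then
$r\leq C\mu$ and $q^4\rho^4\leq C\mu^2$. Consequently, at such points,
\begin{equation}\label{region}
\tau(r^2+q^4\rho^4)\leq C\epsilon^2,\qquad \Phi\leq Cq^2,\qquad
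q^4\rho^2\leq C_1q^3,
\end{equation}
with a constant $C_1\geq1$. If $\epsilon$ is small, $r$ and $\rho$ are
much smaller than the injectivity radii. So $\Phi$ is smooth near these
points, and its first two derivatives on $M\times M$ are bounded there by
$Cq^4$.

Set
\[
\kappa=\frac1{48C_1q^3},\qquad N=\frac{3\cdot72^2q^4}{\kappa}\leq Cq^7,
\qquad \delta=\exp(-C_2q^9),
\]
where $C_2$ will be chosen below. We claim that
\[
W=e^{C_0t}\big(\eta(p)+\eta(p')\big)-\delta\,(e^{N\Phi}-1)
\]
is positive on $\Sigma^t\times\Sigma^t$ for $0\leq t\leq1$. This proves
the theorem. For at $t=1$ and $p=p'$ we have $\Phi=\frac12$, so that
$2e^{C_0}\eta\geq\delta$, and (\ref{split}) applies.

\medskip
\noindent{\em Step 2: the first zero.}
Initially $W>0$. Suppose that $W$ vanishes for the first time at
$(p,p',t)$. Then $\Phi>0$ there, and by (\ref{region})
\begin{equation}\label{small}
\eta(p)+\eta(p')\leq\delta\exp(Cq^9).
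\end{equation}
Take the frames (\ref{frame}) at $p$ and $p'$, and abbreviate $a=a_2$,
$b=b_1$, $a'=a_2'$, $b'=b_1'$. Let $P$ be parallel transport along the
short geodesic from $x'$ to $x$, and let $n$ be a unit tangent of this
geodesic at $x$. If $x=x'$, let $n$ be any unit vector. Put
\[
\sigma=\langle a,n\rangle,\qquad \sigma'=\langle Pa',n\rangle,\qquad
S=\sigma^2+\sigma'^2\leq2 .
\]
Changing the signs of $e_2'$ and $a'$ if necessary, we may assume that
the components of $a$ and $Pa'$ normal to $n$ do not point in opposite
directions. Then
\begin{equation}\label{angle}
|a-Pa'|^2=2-2\sigma\sigma'-2\sqrt{(1-\sigma^2)(1-\sigma'^2)}\leq3S .
\end{equation}

Let $\xi_1,\dots,\xi_5$ be the following tangent vectors of
$\Sigma^t\times\Sigma^t$:
\[
(e_1,0),\quad(0,e_1'),\quad\sqrt\kappa\,(e_2,0),\quad
\sqrt\kappa\,(0,e_2'),\quad\sqrt{1-\kappa}\,(e_2,e_2').
\]
Put $L=\sum_j\nabla^2_{\xi_j,\xi_j}$, where $\nabla^2$ is the Hessian of
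$\Sigma^t\times\Sigma^t$. On functions of $p$ alone, or of $p'$ alone, $L$
is the Laplacian. At the first zero, $(\partial_t-L)W\leq0$. By
(\ref{eta}), the first term of $W$ makes a nonnegative contribution.
Hence $(\partial_t-L)e^{N\Phi}\geq0$.

Let $D$ denote differentiation on $M\times M$. The second fundamental form
of $\Sigma^t\times\Sigma^t$, summed over the $\xi_j$, is $(H(p),H(p'))$,
which is the velocity of the pair $(p,p')$. These two terms cancel in
$(\partial_t-L)e^{N\Phi}$, and the last inequality becomes
\begin{equation}\label{Q}
Q(\xi):=\sum_j\Big[D^2\Phi(\xi_j,\xi_j)+N\,D\Phi(\xi_j)^2\Big]-\Phi_t\leq0 .
\end{equation}
Here $\Phi_t$ is the time derivative at a fixed point of $M\times M$.

Let $\bar\xi_j$ be obtained from $\xi_j$ by replacing
$e_1,e_1',e_2,e_2'$ with $b,b',a,a'$. By (\ref{split}) and (\ref{small}),
\[
|Q(\xi)-Q(\bar\xi)|\leq CNq^8\big(\eta(p)+\eta(p')\big)
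\leq Cq^{15}\delta\exp(Cq^9).
\]
We fix $C_2$ so that the right side is at most $\frac12$ for all $q\geq1$.
To contradict (\ref{Q}), it remains to show that $Q(\bar\xi)\geq1$.

\medskip
\noindent{\em Step 3: product planes.}
For $Z=(X,X')\in T_x\Sigma_1\oplus T_{x'}\Sigma_1$, the second variation
formula gives
\[
\big|D^2\rho^2(Z,Z)-2|X-PX'|^2\big|\leq C\tau\rho^2|Z|^2 .
\]
We also have $|D\rho^2(Z)|\leq2\rho|X-PX'|$ and
$|\partial_t\rho^2|\leq C\tau\rho^2$. The same estimates hold for $r$. It
follows that
\[
D^2\rho^4(Z,Z)\leq12\rho^2|X-PX'|^2+C\tau\rho^4|Z|^2 .
\]

The vectors $\bar\xi_1,\bar\xi_2$ vary only $r$, and they contribute at
least $4-C\tau r^2$ to $Q(\bar\xi)$. The vectors
$\bar\xi_3,\bar\xi_4,\bar\xi_5$ vary only $\rho$. By (\ref{angle}), their
Hessian terms are at least
\[
-q^4\big(24\kappa\rho^2+36\rho^2S+C\tau\rho^4\big).
\]
The gradient terms of $\bar\xi_3$ and $\bar\xi_4$ add up to
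$16N\kappa q^8\rho^6S$. Finally,
$\Phi_t\leq1+C\tau(r^2+q^4\rho^4)$. Using (\ref{region}) and the choice of
$\kappa$, we obtain
\[
Q(\bar\xi)\geq3-C\epsilon^2-\tfrac12
+q^4\rho^2S\,\big(16N\kappa q^4\rho^4-36\big).
\]
Choose $\epsilon$ so that $C\epsilon^2\leq\frac12$. If
$q^4\rho^2\leq1/72$, the last term is at least $-1$. Otherwise
$q^4\rho^4>72^{-2}q^{-4}$, and the last term is nonnegative by the choice
of $N$. In both cases $Q(\bar\xi)\geq1$. This proves Theorem
\ref{gradient}. \hfill$\Box$

\medskip
We do not claim that the dependence on $q$ is sharp, but some dependence
on the initial map is necessary. On the flat torus
$\R^2/2\pi\mathbb Z^2$, the shear $(x_1,x_2+u(x_1,t))$ is a solution when
$u_t=(\arctan(u'/2))'$. If $u(\cdot,0)=k\sin x_1$, then $u(0,t)=0$ and
$\int_0^\pi u\geq2k-\pi t$. So at any fixed time, $\sup|df_t|\to\infty$ as
$k\to\infty$.

\section{A monotonicity formula for the spectral norm}

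We first write the flow in terms of the rotational part of $df$. For a
symplectomorphism $f$, let $R_f$ be the orthogonal factor in the polar
decomposition of $df$, so that $R_fa_j=b_j$. It is a unit section of the
line bundle $\operatorname{Hom}_{\mathbb C}(T\Sigma_1,f^*T\Sigma_2)$.
Define a real one-form $\alpha_f$ on $\Sigma_1$ by
$\nabla R_f=i\alpha_fR_f$.

For the complex structure $J=(J_1,-J_2)$ of $M$, (\ref{frame}) identifies
the complex determinant $e_1\wedge e_2$ with $-iR_f^{-1}$. Because the
second fundamental form of a Lagrangian is totally symmetric,
$\nabla_X(e_1\wedge e_2)=i\langle H,JX\rangle\,e_1\wedge e_2$. Hence
$\alpha_f$ is the mean curvature form $\omega(H,\cdot)$ of the graph. The
velocity $(0,\partial_tf)$ differs from $H$ by a tangent vector, so
solutions satisfy
\begin{equation}\label{flow}
\omega_2(\partial_tf,df(\cdot))=-\alpha_f .
\end{equation}

If $g_2$ does not have constant curvature, we make a change of gauge. Take
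a Moser isotopy $\chi_t$, generated by $Y_t$, with $\chi_0=\mathrm{id}$
and $\chi_t^*\omega_2(t)=\omega_2(0)$. Replace $f_t$ by
$\chi_t^{-1}\circ f_t$, $g_2$ by $\chi_t^*g_2$, and the connection
$\nabla$ on $T\Sigma_2$ by $\nabla+i\zeta$, where
$\zeta=\chi_t^*(\iota_{Y_t}\omega_2(t))$. This adds $f^*\zeta$ to
$\alpha_f$, and (\ref{flow}) remains true. By (\ref{ricci}),
$d\zeta=(K_2-c)\omega_2$. Thus, in this section, we may assume that
$\omega_2$ is independent of $t$, that (\ref{flow}) holds, and that
\begin{equation}\label{conn}
\nabla e=i\beta_2e\quad\Longrightarrow\quad d\beta_2=-c\,\omega_2
\end{equation}
for every local unit vector field $e$ on $\Sigma_2$.

Next we recall what we need about spectral invariants. A Hamiltonian $F_s$
on $\Sigma_2$ generates an isotopy $\phi_s$, $0\leq s\leq1$, by
$\iota_{X_s}\omega_2=-dF_s$. A capped orbit $(y,w)$ consists of a fixed
point $y$ of $\phi_1$ and a disc $w$ bounded by the loop $\phi_s(y)$. Its
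action is
\[
\mathcal A(y,w)=\int_0^1F_s(\phi_s(y))\,ds-\int_w\omega_2 .
\]
Let $c_+(F)$ be the spectral invariant of the fundamental class. Let
$c_-(F)=-c_+(\bar F)$, where $\bar F$ generates the inverse isotopy. Put
$\gamma(F)=c_+(F)-c_-(F)$, and let $\gamma(h)$ be the infimum of
$\gamma(F)$ over all $F$ with $\phi_1=h$. The first three facts below are
due to Schwarz \cite{sc} and Oh \cite{oh2,oh3}. The fourth is due to
Seyfaddini \cite{se}.

\begin{enumerate}
\item[(S1)] For $F$ of mean zero, $c_\pm(F)$ depends only on the homotopy
class of the isotopy with fixed ends. Moreover
$|c_\pm(F)-c_\pm(F')|\leq\int_0^1\max|F_s-F_s'|\,ds$.
\item[(S2)] If all fixed points of $\phi_1$ are nondegenerate, then
$c_+(F)$ is the action of a capped orbit with the Conley--Zehnder index of
a maximum of a $C^2$-small Morse function. The same holds for $c_-(F)$
with a minimum.
\item[(S3)] $\gamma(h)>0$ unless $h=\mathrm{id}$.
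\item[(S4)] On a closed surface, $\gamma(h)\to0$ when Hamiltonian
diffeomorphisms $h$ tend uniformly to the identity.
\end{enumerate}

We call capped orbits with the two indices in (S2) {\em of maximum type}
and {\em of minimum type}. In dimension two the index is determined by
winding numbers \cite[Appendix]{hwz}. In a trivialization over $w$, the
linearized flow along an orbit of maximum type turns every ray through a
total angle in $(-2\pi,0)$. For minimum type the angle lies in $(0,2\pi)$.

The following lemma concerns a fixed time.

\begin{lem}\label{index}
Let $\tilde f$ be a symplectomorphism, let $\phi_s$ be a symplectic
isotopy of $\Sigma_2$ starting at the identity, and let
$f=\phi_1\circ\tilde f$.
\begin{enumerate}
\item[(i)] $[\alpha_f-\alpha_{\tilde f}]=-c\,f^*\Flux(\phi)$, where
$\Flux(\phi)=\int_0^1[\iota_{X_s}\omega_2]\,ds$.
\item[(ii)] Suppose that the isotopy is Hamiltonian, and write
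$\alpha_f-\alpha_{\tilde f}=d\Theta$. Let $(y_+,w_+)$ and $(y_-,w_-)$ be
nondegenerate capped orbits of maximum and minimum type, and put
$x_\pm=\tilde f^{-1}(y_\pm)$. Then
\[
\Theta(x_+)-\Theta(x_-)\leq
c\,\big(\mathcal A(y_+,w_+)-\mathcal A(y_-,w_-)\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $f^s=\phi_s\circ\tilde f$. Over $\Sigma_1\times[0,1]$, write
$\nabla R_{f^s}=i\beta R_{f^s}$ with $\beta=\alpha_{f^s}+B_s\,ds$. By
(\ref{conn}), $d\beta$ is the pullback of $K_1\omega_1-c\,\omega_2$ under
$(x,s)\mapsto(x,f^s(x))$. Contracting with $\partial_s$ gives
\[
\partial_s\alpha_{f^s}=dB_s-c\,(f^s)^*(\iota_{X_s}\omega_2).
\]
Integration in $s$ proves (i). In the Hamiltonian case it also shows that
we may take
\[
\Theta(x)=\int_0^1B_s(x)\,ds+c\int_0^1F_s(f^s(x))\,ds .
\]

Let $(y,w)$ be a capped orbit and let $x=\tilde f^{-1}(y)$. Choose a unit
section $e$ of $w^*T\Sigma_2$ and a positive orthonormal basis of
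$T_x\Sigma_1$. In these frames $df^s_x=e^{i\psi(s)}P_s$, where $\psi$ is
continuous and $P_s$ is symmetric and positive definite. We have
$B_s(x)=\psi'(s)+\beta_2(X_s)$. By (\ref{conn}) and Stokes' theorem,
\begin{equation}\label{Theta}
\Theta(x)=\psi(1)-\psi(0)+c\,\mathcal A(y,w).
\end{equation}

The matrix $P_0^{-1}P_1$ has a positive eigenvalue. Let $\xi$ be a
corresponding eigenvector. Since $\langle P_s\xi,\xi\rangle>0$, the path
$P_s\xi$ stays in an open half-plane. It ends on the ray where it began,
so its total turning is zero. Therefore $\psi(1)-\psi(0)$ is exactly the
total turning of $df^s(\xi)=d\phi_s(d\tilde f(\xi))$. This is negative for
maximum type and positive for minimum type. Now (ii) follows from
(\ref{Theta}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{contraction}]
Let $Z_t$ be the vector field that generates $h_t$. Differentiating
$f_t=h_t\circ\tilde f_t$ and using (\ref{flow}), we find
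\begin{equation}\label{generator}
f_t^*(\iota_{Z_t}\omega_2)=-(\alpha_{f_t}-\alpha_{\tilde f_t}).
\end{equation}
Take any symplectic isotopy from the identity to $h_{t_0}$ and continue it
along the path $h_t$. Let $\Flux(t)$ be the flux of the resulting isotopy
to $h_t$. By (\ref{generator}) and Lemma \ref{index}(i),
$\frac d{dt}\Flux=c\Flux$. Thus
\begin{equation}\label{flux}
\Flux(t)=e^{c(t-t_0)}\Flux(t_0).
\end{equation}

Now let the initial isotopy be Hamiltonian. Then the flux vanishes for all
$t$, so $\alpha_{f_t}-\alpha_{\tilde f_t}=d\Theta_t$ with $\Theta_t$
smooth in $t$. By (\ref{generator}), the path $h_t$ is generated by the
Hamiltonian $\Theta_t\circ f_t^{-1}$.

In order to use (S2), we perturb. Choose functions $E_1,\dots,E_k$ whose
differentials span every cotangent space of $\Sigma_2$. For $v\in\R^k$,
let $\pi_v$ be the time-one map of $\sum v_jE_j$. Near $v=0$, the map
$v\mapsto\pi_v(y)$ is a submersion for every $y$. By the transversality
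theorem and Fubini's theorem, almost every small $v$ has the following
property: for almost every $t$, all fixed points of $\pi_vh_t$ are
nondegenerate. Fix such a $v$ and put $f^v_t=\pi_v\circ f_t$.

Join the identity to $\pi_vh_t$ by three paths: the initial isotopy, then
$\pi_{sv}h_{t_0}$ for $0\leq s\leq1$, and then $\pi_vh_{t'}$ for
$t_0\leq t'\leq t$. The last path is generated by
$\Theta_{t'}\circ(f^v_{t'})^{-1}$. Normalize all Hamiltonians to have mean
zero. Let $c^v_\pm(t)$ be the spectral invariants of this isotopy, and let
$\gamma^v=c^v_+-c^v_-$. By (S1) these are Lipschitz functions of $t$.

Consider a time $t$ at which $c_\pm^v$ are differentiable and $\pi_vh_t$
is nondegenerate. There are finitely many classes of capped orbits of each
type, since on the sphere the index determines the capping. They continue
smoothly to nearby times and account for all orbits of these types at
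those times. A capped orbit is a critical point of the action, so the time
derivative of its action is the value of the normalized generator of
$\pi_vh_t$ at the fixed point. By (S2), $c_+^v$ agrees with one such
branch of maximum type along a sequence of times tending to $t$. It
therefore has the same value and the same derivative as this branch at
$t$. The same is true of $c_-^v$. Hence
\[
\frac d{dt}\gamma^v=\Theta_t(x_+)-\Theta_t(x_-),
\]
where the points $f^v_t(x_\pm)=\tilde f_t(x_\pm)$ carry capped orbits of
maximum and minimum type with actions $c_\pm^v(t)$.

Apply Lemma \ref{index}(ii) to $f_t^v$ and $\tilde f_t$. It gives
$\Theta^v_t(x_+)-\Theta^v_t(x_-)\leq c\gamma^v(t)$, where
\[
d(\Theta_t^v-\Theta_t)=\alpha_{f_t^v}-\alpha_{f_t}=O(|v|)
\]
uniformly on $[t_0,t_1]$. Thus
$\frac d{dt}\gamma^v\leq c\gamma^v+O(|v|)$ for almost every $t$. We
integrate and let $v\to0$, using (S1). Taking the infimum over the initial
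isotopy completes the proof.
\end{proof}

\section{Proof of the main theorem}

\noindent{\em Existence.}
Let $f\in\cS$. Since $f$ is uniformly continuous, for every sufficiently
small $\tau$ there is a $q$ for which $m_f$ satisfies (\ref{hyp}). These
strict inequalities persist in a $C^0$ neighborhood $U$ of $f$. By Theorem
\ref{gradient}, the solutions with smooth initial maps in $U$ share a
positive lower bound for $\eta$ at time $\tau$. By (\ref{eta}), Lemma
\ref{curv} and (\ref{nonpar}), they share bounds for all space and time
derivatives on each interval $[2\tau,T]$.

Choose smooth symplectomorphisms $f^j\to f$, and let $f^j_t$ be their
solutions from Theorem \ref{smooth}. A diagonal subsequence converges
smoothly on compact subsets of $\Sigma_1\times(0,\infty)$ to a family
$f_t$ that solves (\ref{nonpar}). Each $f_t$ pulls $\omega_2(t)$ back to
$\omega_1(t)$. It is therefore a covering of degree one, that is, a
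symplectomorphism. Estimate (\ref{initial}) passes to the limit with
$f_0=f$, so the solution starts from $f$.

\medskip
\noindent{\em Uniqueness.}
Suppose that $f_t$ and $\tilde f_t$ both start from $f$. We use the gauge
of Section 4. The maps $h_t=f_t\circ\tilde f_t^{-1}$ tend uniformly to the
identity as $t\to0$, because
\[
\sup_yd(h_t(y),y)=\sup_xd(f_t(x),\tilde f_t(x)).
\]

We claim that every $h_{t_1}$, $t_1>0$, is Hamiltonian. On the sphere this
is true of all symplectomorphisms, so assume that the genus is positive.
For small $t_0$, the map $h_{t_0}$ is homotopic to the identity along
short geodesics. By Baer's and Moser's theorems it is the endpoint of a
symplectic isotopy $\phi_s$. We may assume that the trajectories of
$\phi_s$ are homotopic, with fixed ends, to these geodesics. In genus at
least two this is automatic, since $\pi_1$ has trivial center. On the
torus it is achieved by composing with a loop of translations. For every
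closed one-form $\nu$,
\[
\int_{\Sigma_2}\nu\wedge\Flux(\phi)
=\int_{\Sigma_2}\Big(\int_{\{\phi_s(y)\}}\nu\Big)\,\omega_2(y).
\]
Hence $\Flux(\phi)\to0$ as $t_0\to0$. By (\ref{flux}), $h_{t_1}$ is the
endpoint of symplectic isotopies of arbitrarily small flux. The fluxes of
all isotopies ending at $h_{t_1}$ form a coset of the flux group, which is
trivial or a lattice. So one of them is zero, and $h_{t_1}$ is Hamiltonian
\cite[Chapter 10]{ms}.

Now Theorem \ref{contraction} and (S4) give
\[
\gamma(h_{t_1})\leq e^{c(t_1-t_0)}\gamma(h_{t_0})\longrightarrow0
\qquad\text{as }t_0\to0 .
\]
By (S3), $h_{t_1}=\mathrm{id}$. This completes the proof of (a).

\medskip
\noindent{\em Continuous dependence.}
The bounds in the existence proof pass to limits. They therefore hold for
all initial maps in $U\cap\cS$, and (\ref{initial}) holds for all initial
maps in $\cS$. Let $f^j\to f$ in $\cS$. Every subsequence of the solutions
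$f^j_t$ has a further subsequence that converges smoothly on compact
subsets of $\Sigma_1\times(0,\infty)$. By (\ref{initial}) the limit starts
from $f$, so it equals $f_t$. Continuity at $t=0$ follows from
(\ref{initial}) and the equicontinuity of the $f^j$. This proves (b).

\medskip
\noindent{\em Convergence.}
The first assertion of (c) is Theorem \ref{smooth}, applied from time $1$.
For the second, let the metrics have constant curvature, scaled so that
$c\in\{-1,0,1\}$. By (b), it suffices to find a neighborhood $U$ of $f$ in
$\cS$ and constants $\mu,C_k>0$ such that
\begin{equation}\label{decay}
\|\partial_tf'_t\|_{C^k}\leq C_ke^{-\mu t}\qquad(f'\in U,\ t\geq2).
\end{equation}
Here the constants may depend on $f$. We begin with a neighborhood on
which the maps $f_1'$ are bounded in every $C^k$. If $c\geq0$, then
$\min\eta$ is nondecreasing, and Lemma \ref{curv} bounds all derivatives
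uniformly for $t\geq2$.

If $c=1$, comparison in (\ref{eta}) gives $1-\eta\leq Ce^{-2t}$. Thus
$(f'_t)^*g_2-g_1$ decays exponentially in $C^0$, and by interpolation in
every $C^k$. The tensor $\nabla df_t'$ corresponds to the difference of
the Levi-Civita connections of these two metrics. So (\ref{decay}) follows
from (\ref{nonpar}).

If $c=0$, then $f_t'$ is symplectically isotopic to an affine map, for
which $\alpha=0$. By Lemma \ref{index}(i), $\alpha_{f'_t}=d\theta$ for a
real-valued Lagrangian angle $\theta$, and $\heat\theta=0$ (see
\cite{sm}). The area element is nonincreasing, and the induced metrics
satisfy a uniform Poincar\'e inequality. Hence
$V(t)=\min_{a\in\R}\int_{\Sigma^t}(\theta-a)^2$ satisfies
\[
V'\leq-2\int_{\Sigma^t}|\nabla\theta|^2\leq-C^{-1}V .
\]
Interpolation and (\ref{flow}) give (\ref{decay}).

If $c=-1$, Wang's integral estimate \cite[Lemma 3.1]{w2} states that
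$e^t\int_{\Sigma^t}|H|^2/\eta$ is nonincreasing. So
$\int_{\Sigma^t}|H|^2\leq Ce^{-t}$ for $t\geq1$, uniformly on $U$. Since
$f_t$ converges smoothly to a diffeomorphism, there is a $\delta>0$ with
$\eta\geq3\delta$ along $f_t$ for $t\geq1$. Given $T\geq2$, we use (b) to
shrink $U$ so that $\eta\geq2\delta$ on $[1,T]$ for all $f'\in U$. As long
as $\eta\geq\delta$, Lemma \ref{curv} and interpolation give (\ref{decay})
with $\mu=\frac14$ and with constants independent of $T$. During this
time $\eta$, viewed as a function on $\Sigma_1$, changes after time $T$ by
at most $Ce^{-T/4}$. Choose $T$ so that this is less than $\delta$. Then
$\eta>\delta$ for all $t\geq1$, and (\ref{decay}) holds. This proves (c).

\medskip
\noindent{\em Lipschitz maps.}
Let $\ell=\Lip(f)$, which is at least $1$. Then (\ref{hyp}) holds with
$q=3\ell$ for all small $\tau$. So $|df_t|$ is bounded uniformly as
$t\to0$, and Lemma \ref{curv} gives
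$|\nabla^kdf_t|\leq C(k,\ell)t^{-k/2}$.

Let $f$ be differentiable at $x$, and let $t_j\to0$. Rescale the flow
parabolically by $t_j^{-1/2}$ in normal coordinates at $x$ and $f(x)$. A
subsequence converges smoothly on compact subsets of
$\R^2\times(0,\infty)$ to a uniformly Lipschitz solution $u_t$ of the
Euclidean form of (\ref{nonpar}). By (\ref{initial}), the difference
$u_t(z)-df_x(z)$ is bounded by $C\ell\sqrt t$. Its components solve the
linear equation $w_t=G^{ij}w_{ij}$, whose coefficients are bounded. They
vanish by the maximum principle. Evaluating at time $1$ shows that
$df_{t_j}(x)\to df_x$. Thus $df_t\to df$ almost everywhere, and by
dominated convergence in every $L^p$ with $p<\infty$.

Finally, put $\eta_0=2\ell/(1+\ell^2)$ and $w=(\eta_0-e^{C_0t}\eta)_+$.
By (\ref{eta}), $w$ is a subsolution of the heat equation, so
\[
\frac d{dt}\int_{\Sigma^t}w^2\leq C\int_{\Sigma^t}w^2 .
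\]
The integral tends to zero as $t\to0$, because $df_t\to df$ boundedly
almost everywhere and $|df|\leq\ell$. Hence $w\equiv0$, that is,
$\eta\geq e^{-C_0t}\eta_0$. This gives
$\limsup_{t\to0}\Lip(f_t)\leq\ell$. The inequality
$\liminf_{t\to0}\Lip(f_t)\geq\ell$ follows from uniform convergence. This
proves (d), and Theorem \ref{main}. \hfill$\Box$

\medskip
Corollary \ref{retract} follows from (a), (b) and (c). Indeed, uniqueness
shows that minimal symplectomorphisms are stationary and that the flow
commutes with isometries. For Corollary \ref{approx}, choose Moser
isotopies with $\chi_{i,0}=\mathrm{id}$ and
$\chi_{i,t}^*\omega_i(t)=\omega_i(0)$. By (d), the maps
$\chi_{2,t}^{-1}\circ f_t\circ\chi_{1,t}$ have the required properties as
$t\to0$.

\begin{thebibliography}{99}

\bibitem{ac} B. Andrews and J. Clutterbuck, \textit{Time-interior gradient
estimates for quasilinear parabolic equations.} Indiana Univ. Math. J. 58
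(2009), 351--380.

\bibitem{cch} A. Chau, J. Chen and W. He, \textit{Lagrangian mean
curvature flow for entire Lipschitz graphs.} Calc. Var. Partial
Differential Equations 44 (2012), 199--220.

\bibitem{ch} B. Chow, \textit{The Ricci flow on the $2$-sphere.}
J. Differential Geom. 33 (1991), 325--334.

\bibitem{dp} S. Daneri and A. Pratelli, \textit{Smooth approximation of
bi-Lipschitz orientation-preserving homeomorphisms.} Ann. Inst. H.
Poincar\'e Anal. Non Lin\'eaire 31 (2014), 567--589.

\bibitem{ec} K. Ecker, \textit{Regularity theory for mean curvature flow.}
Birkh\"auser, Boston, 2004.

\bibitem{eh} K. Ecker and G. Huisken, \textit{Interior estimates for
hypersurfaces moving by mean curvature.} Invent. Math. 105 (1991),
547--569.

\bibitem{es} L. C. Evans and J. Spruck, \textit{Motion of level sets by
mean curvature. I.} J. Differential Geom. 33 (1991), 635--681.

\bibitem{fa} A. Fathi, \textit{Structure of the group of homeomorphisms
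preserving a good measure on a compact manifold.} Ann. Sci. \'Ecole Norm.
Sup. 13 (1980), 45--93.

\bibitem{ha} R. S. Hamilton, \textit{The Ricci flow on surfaces.}
Contemp. Math. 71 (1988), 237--262.

\bibitem{hwz} H. Hofer, K. Wysocki and E. Zehnder, \textit{Finite energy
foliations of tight three-spheres and Hamiltonian dynamics.} Ann. of Math.
157 (2003), 125--255.

\bibitem{ko} N. Korevaar, \textit{An easy proof of the interior gradient
bound for solutions to the prescribed mean curvature equation.} Proc.
Sympos. Pure Math. 45, Part 2 (1986), 81--89.

\bibitem{le} P.-H. Lee, \textit{Deforming area-preserving maps between
surfaces by mean curvature flow coupled with Ricci flow.}
arXiv:2609.19724.

\bibitem{lw} T.-K. Lee and M.-T. Wang, \textit{Almost isoclinic Lagrangian
mean curvature flow.} arXiv:2611.36660.

\bibitem{ms} D. McDuff and D. Salamon, \textit{Introduction to symplectic
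topology.} Third edition, Oxford University Press, 2017.

\bibitem{oh1} Y.-G. Oh, \textit{$C^0$-coerciveness of Moser's problem and
smoothing area preserving homeomorphisms.} arXiv:math/0601183.

\bibitem{oh2} Y.-G. Oh, \textit{Construction of spectral invariants of
Hamiltonian paths on closed symplectic manifolds.} The breadth of
symplectic and Poisson geometry, Progr. Math. 232, Birkh\"auser, 2005,
525--570.

\bibitem{oh3} Y.-G. Oh, \textit{Spectral invariants, analysis of the Floer
moduli space, and geometry of the Hamiltonian diffeomorphism group.} Duke
Math. J. 130 (2005), 199--295.

\bibitem{pw} J. Palmer and C. Woodward, \textit{Invariance of immersed
Floer cohomology under Maslov flows.} arXiv:1804.06799.

\bibitem{sc} M. Schwarz, \textit{On the action spectrum for closed
symplectically aspherical manifolds.} Pacific J. Math. 193 (2000),
419--461.

\bibitem{se} S. Seyfaddini, \textit{$C^0$-limits of Hamiltonian paths and
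the Oh--Schwarz spectral invariants.} Int. Math. Res. Not. (2013), no. 21,
4920--4960.

\bibitem{si} J.-C. Sikorav, \textit{Approximation of a volume-preserving
homeomorphism by a volume-preserving diffeomorphism.} Preprint, 2007.

\bibitem{sm} K. Smoczyk, \textit{Angle theorems for the Lagrangian mean
curvature flow.} Math. Z. 240 (2002), 849--883.

\bibitem{ty} R. P. Thomas and S.-T. Yau, \textit{Special Lagrangians,
stable bundles and mean curvature flow.} Comm. Anal. Geom. 10 (2002),
1075--1113.

\bibitem{w1} M.-T. Wang, \textit{Deforming area preserving diffeomorphism
of surfaces by mean curvature flow.} Math. Res. Lett. 8 (2001), 651--662.

\bibitem{w3} M.-T. Wang, \textit{The mean curvature flow smoothes
Lipschitz submanifolds.} Comm. Anal. Geom. 12 (2004), 581--599.

\bibitem{w2} M.-T. Wang, \textit{A convergence result of the Lagrangian
mean curvature flow.} arXiv:math/0508354.

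\end{thebibliography}
\end{document}
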